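\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tO}{\tilde{O}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dem}{\mathrm{dem}}

\title{Augmenting Local Edge Connectivity via Gomory--Hu Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that edge connectivity augmentation with arbitrary pairwise demands can be solved deterministically using $O(\log^4 n)$ Gomory--Hu trees, and hence in poly-logarithmic max-flow time, which is $m^{1+o(1)}$. The same bound holds for splitting off a vertex while preserving all pairwise connectivities, as in Mader's theorem. The best previous algorithms for both problems compute $\Theta(n)$ Gomory--Hu trees. Almost-linear time was known only when all demands are equal to one target on one set of terminals, and only with randomization.
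\end{abstract}

\section{Introduction}\label{sec:intro}

The input to the \emph{local edge connectivity augmentation} problem is an undirected graph $G=(V,E)$ with integer edge weights $w$, together with a list of vertex pairs $\{u,v\}$ that have positive integer \emph{demands} $r(u,v)$. The task is to find a weighted edge set $F$ on $V$ of least total weight such that $\lambda_{G+F}(u,v)\ge r(u,v)$ for every listed pair. Here $\lambda(u,v)$ is the value of a minimum $u$--$v$ cut, and an edge of weight $w$ counts as $w$ parallel unit edges. We write $n$ for the number of vertices and $m$ for the total number of vertices, edges and listed demands. As in \cite{CLP22b,CHLP23}, all input numbers are polynomially bounded in $n$.\footnote{$\tO(\cdot)$ hides poly-logarithmic factors. Since $\lambda(u,v)\ge\min\{\lambda(u,x),\lambda(x,v)\}$, any list of demands can be replaced by a maximum spanning forest of it. In particular, a common target for all pairs needs only $n-1$ demands.}

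Most work has concerned the \emph{global} case, where every pair has the same demand $\tau$. Watanabe and Nakamura~\cite{WN87} gave the first polynomial algorithm. Nagamochi and Ibaraki~\cite{NI97} obtained $\tO(mn)$ time, which to our knowledge is still the best deterministic bound for weighted graphs. With randomization, Bencz\'ur and Karger~\cite{BK00} obtained $\tO(n^2)$ time. Cen, Li and Panigrahi improved this first to poly-logarithmically many max-flows~\cite{CLP22a} and then to $\tO(m)$ time~\cite{CLP22b}. Cen, He, Li and Panigrahi~\cite{CHLP23} extended the randomized max-flow bound to the \emph{Steiner} case, where the demand is $\tau$ between any two terminals and zero otherwise.

For arbitrary demands, Frank~\cite{Frank92} proved that the problem is polynomial. The fastest known implementation of his method computes $\Theta(n)$ Gomory--Hu trees (see \cite[Section 2.1]{CHLP23}), which takes $n\cdot m^{1+o(1)}$ time. We remove the factor $n$. Let $\MF(m)\ge m$ be the time for a maximum flow in a network with $m$ edges and polynomially bounded capacities; as usual, we assume $\MF(2m)=O(\MF(m))$.

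\begin{theorem}\label{thm:augment}
Local edge connectivity augmentation, with arbitrary demands, has a deterministic algorithm with running time $\tO(\MF(m))$.
\end{theorem}

With the deterministic max-flow algorithm of~\cite{BCK+23}, the running time is $m^{1+o(1)}$. The dependence on max-flow is natural: for a single large demand the optimum is $r(u,v)-\lambda_G(u,v)$, so the problem contains that of computing an undirected max-flow value. In the global case, Theorem~\ref{thm:augment} improves the deterministic bound from $\tO(mn)$ to $m^{1+o(1)}$, although it does not match the randomized $\tO(m)$ bound of~\cite{CLP22b}.

The main tool for augmentation is \emph{splitting off}, which replaces two unit edges $(s,u)$ and $(s,v)$ by a unit edge $(u,v)$, or by nothing if $u=v$. Lov\'asz~\cite{Lovasz79} showed how to eliminate a vertex $s$ in this way while preserving the global connectivity of the other vertices. Mader~\cite{Mader78} showed that all their pairwise connectivities can be preserved, provided that $s$ has even degree and no incident bridge. (A bridge is a unit edge that lies on no cycle.)

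The papers \cite{NI97,BK00,CLP22a,CLP22b,CHLP23} also give splitting-off algorithms, with the running times above, but these preserve only global or Steiner connectivity. For Mader's theorem, Lau and Yung~\cite{LY13} improved on Gabow~\cite{Gabow94}. On unweighted graphs with largest requirement $r_{\max}$, they obtained deterministic $\tO(m+r_{\max}^2n^2)$ time and randomized $\tO(m+r_{\max}^3n)$ time. On weighted graphs their method uses $\Theta(n)$ Gomory--Hu trees. Here too we remove the factor $n$:

\begin{theorem}\label{thm:split}
Let $s$ be a vertex of even degree with no incident bridge. There is a deterministic algorithm with running time $\tO(\MF(m))$ that splits off all edges at $s$ and preserves $\lambda(u,v)$ for all $u,v\neq s$. It adds $O(n\log n)$ distinct edges.
\end{theorem}

Finally, in the \emph{degree-constrained} problem, the new edges at each vertex $v$ may have total weight at most $\beta(v)$. The algorithm must return an optimal solution or report that none exists. In this version, demands equal to $1$ are a real obstacle.

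\begin{theorem}\label{thm:degree}
Degree-constrained local edge connectivity augmentation has a deterministic algorithm with running time $\tO(\MF(m))$ if no demand equals $1$, or if $G$ is connected. Without these hypotheses, it is NP-hard even to decide whether a solution exists.
\end{theorem}

The global degree-constrained problem with $\tau=1$ only asks for a tree on the components of $G$ with bounded degrees, which is easily found in linear time. Thus every problem solved in~\cite{CLP22a} is covered, without randomization.

\subsection{Our Techniques}

We keep the two steps of Frank's method~\cite{Frank92}. The first, \emph{external augmentation}, meets the demands with a minimum weight of edges to a new vertex $s$. The second splits off $s$. The known implementations for arbitrary demands handle one neighbor or one pair of neighbors of $s$ at a time. The fast algorithms for the global and Steiner cases avoid this by using a laminar family of extreme sets. We do not use extreme sets.

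Our main observation is a \emph{repair lemma}. Suppose that we delete or split off many edges at $s$ at once, with no regard for the demands. From two Gomory--Hu trees we can read off two families of disjoint violated cuts, such that undoing the operations inside these cuts restores every demand. It remains to choose batches of operations of which many survive.

For external augmentation, we double the amount deleted at each vertex until the vertex is caught in a violated cut. One such pass reduces the distance to the optimum by a constant factor, up to a small additive error. On a scaled and perturbed instance, this gives an exact solution of the dual problem. The dual solution then divides the instance into independent subproblems, much as in Fujishige's decomposition algorithm for polymatroids~\cite{Fuj80}. We obtain:

\begin{theorem}\label{thm:external-intro}
External augmentation with arbitrary demands and degree constraints can be solved deterministically using $O(\log^3 n)$ Gomory--Hu trees and $\tO(m)$ additional time.
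\end{theorem}

For splitting off, we pair the edges at $s$ according to an expander. A violated cut contains at most about half of these edges, so a constant fraction of the pairs survive the repair. This works when the edges at $s$ are heavy on average. Otherwise, we lower all demands by one and find the edges at $s$ that become redundant. If there are few of them, we can contract the graph so that the edges at $s$ are heavy again. If there are many, we show that any three of them contain a pair that can be split off, and that many such pairs can be split off together. Separate treatment of the last unit of connectivity goes back to~\cite{BK00}, and random matchings were used for that unit in~\cite{CHLP23}.

Each round removes a constant fraction of the degree of $s$. So all three main algorithms use $O(\log^4 n)$ Gomory--Hu trees and $\tO(m)$ additional time. The bounds in terms of $\MF(m)$ follow from the recent Gomory--Hu tree algorithm of Probst Gutenberg and Yuan~\cite{PY26}. The earlier algorithm of~\cite{AKL+25} already suffices for deterministic $m^{1+o(1)}$ time.

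\paragraph{Roadmap.} Section~\ref{sec:external} proves the repair lemma and Theorem~\ref{thm:external-intro}. Section~\ref{sec:split} proves Theorem~\ref{thm:split}. Section~\ref{sec:augment} combines them to prove Theorems~\ref{thm:augment} and~\ref{thm:degree}.

\section{Algorithm for External Augmentation}\label{sec:external}

An \emph{instance} consists of a graph $H$ on $V\cup\{s\}$ and demands on pairs of its vertices; a demand may involve $s$. For $X\subseteq V$, let $\delta_H(X)$ be the weight of the edges leaving $X$. Let $R(X)$ be the largest demand with exactly one endpoint in $X$, or $0$ if there is none. The \emph{slack} of $X$ is
\[
\sigma_H(X):=\delta_H(X)-R(X).
\]
We call $X$ \emph{tight} if its slack is zero and \emph{violated} if its slack is negative. All demands are met exactly when no set is violated, and then we call $H$ \emph{satisfied}. When we contract a set of vertices, the edges and demands inside it disappear, parallel edges are added up, and parallel demands are replaced by the largest one.

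Vectors are nonnegative and integral, and $z(X):=\sum_{v\in X}z(v)$. We write $b_H(v)$ for the weight of $(s,v)$, and $H+z$ for the graph in which this weight is raised by $z(v)$ for every $v\in V$. The vector $z$ is a \emph{cover} of $H$ if $H+z$ is satisfied. A cover is \emph{minimal} if no coordinate can be lowered.

A \emph{subpartition} $\cX$ is a possibly empty family of disjoint nonempty subsets of $V$. Put $\dem_H(\cX):=-\sum_{X\in\cX}\sigma_H(X)$, and let $\nu(H)$ be the maximum of this quantity. We call $\cX$ \emph{optimal} if it attains the maximum. Discarding tight members keeps it optimal, so we may assume that all its members are violated.

A Gomory--Hu tree~\cite{GH61} of a graph is a weighted tree on its vertices in which, for every $u\ne v$, a lightest edge on the $u$--$v$ path has weight $\lambda(u,v)$ and its removal defines a minimum $u$--$v$ cut of the graph.

\begin{theorem}[Probst Gutenberg and Yuan~{\cite[Theorem 1.1]{PY26}}]\label{thm:gh}
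A Gomory--Hu tree of an undirected graph with $m$ edges and polynomially bounded weights can be computed deterministically in $\tO(\MF(m))$ time.
\end{theorem}

By a \emph{GH call} we mean one Gomory--Hu tree computation on a graph with $O(n)$ vertices, $\tO(m)$ edges and polynomially bounded weights, plus $\tO(m)$ other work. One GH call tests whether an instance is satisfied. We prove Theorem~\ref{thm:external-intro} in the following form.

\begin{theorem}\label{thm:external}
An optimal subpartition can be found with $O(\log^2 n)$ GH calls. Given a cover $\beta$ and an ordering of $V$, the lexicographically smallest cover $z\le\beta$ can be found with $O(\log^3 n)$ GH calls. This cover is minimal, and $z(V)=\nu(H)$.
\end{theorem}

The next three lemmas are standard and essentially due to Frank~\cite{Frank92}. We include the short proofs.

\begin{lemma}\label{lem:uncross}
For any instance and any $X,Y\subseteq V$, at least one of the following holds:
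\begin{align}
\sigma_H(X)+\sigma_H(Y)&\ge\sigma_H(X\cap Y)+\sigma_H(X\cup Y),\label{eq:sub}\\
\sigma_H(X)+\sigma_H(Y)&\ge\sigma_H(X\setminus Y)+\sigma_H(Y\setminus X)+2b_H(X\cap Y).\label{eq:posi}
\end{align}
\end{lemma}
\begin{proof}
Both inequalities hold with $\delta_H$ in place of $\sigma_H$, since $s\notin X\cup Y$. The sets $X,Y$ divide $V\cup\{s\}$ into four regions. Call $X\cap Y$ \emph{opposite} to the complement of $X\cup Y$, and $X\setminus Y$ opposite to $Y\setminus X$. A set and its complement have the same value of $R$. So it suffices to find two opposite regions whose $R$-values sum to at least $R(X)+R(Y)$.

Assume $R(X)\ge R(Y)$ and $R(X)>0$. A demand attaining $R(X)$ has its ends in two regions, both of value at least $R(X)$. If they are opposite, we are done. Otherwise their union is $Y$ or its complement. Then one of the other two regions has value at least $R(Y)$, and it is opposite to one of the first two.
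\end{proof}

\begin{lemma}\label{lem:minmax}
Every cover $z$ has $z(V)\ge\nu(H)$, with equality if $z$ is minimal. If $z$ is minimal and $\cX$ is optimal, then $z$ vanishes outside $\bigcup\cX$ and every member of $\cX$ is tight in $H+z$.
\end{lemma}
\begin{proof}
The inequality follows by summing $z(X)\ge-\sigma_H(X)$ over an optimal subpartition. If $z$ is minimal, every vertex of its support lies in a tight set of $H+z$. Choose a family of tight sets that covers the support and has least total size. If two members $X,Y$ intersect, Lemma~\ref{lem:uncross} lets us replace them by $X\cup Y$, or else shows that $z(X\cap Y)=0$ and lets us replace them by $X\setminus Y$ and $Y\setminus X$. Both reduce the total size. So the family is a subpartition, and $z(V)\le\nu(H)$. The last claim is the condition for equality in the sum.
\end{proof}

We say that $Y$ \emph{divides} $X$ if both $X\cap Y$ and $X\setminus Y$ are nonempty.

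\begin{lemma}\label{lem:contract}
Let $\cX$ be a subpartition of tight sets. Suppose that no subset of a member is violated, and that every violated set divides some member. Then $H$ is satisfied.
\end{lemma}
\begin{proof}
Otherwise, take a violated set $Y$ that divides the fewest members, and a member $X$ that it divides. The sets $X\cap Y$ and $X\setminus Y$ are not violated. By Lemma~\ref{lem:uncross}, $Y\cup X$ or $Y\setminus X$ is violated. Both divide fewer members than $Y$.
\end{proof}

We now come to the repair lemma. There are two kinds of \emph{moves}. A \emph{deletion} removes a unit edge $(s,v)$, and lies \emph{inside} $X\subseteq V$ if $v\in X$. A \emph{split} splits off unit edges $(s,u)$ and $(s,v)$, and lies inside $X$ if $u,v\in X$. A move inside $X$ lowers $\delta(X)$, by $1$ for a deletion and by $2$ for a split. Any other move leaves $\delta(X)$ unchanged.

A \emph{batch} $B$ is a collection of moves that use distinct unit edges. We store it with multiplicities, and all our batches have $O(n)$ distinct moves. Let $H_B$ be the graph after performing $B$, so that
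\[
\delta_{H_B}(X)=\delta_H(X)-\ell_B(X),
\]
where $\ell_B(X)$ is the total loss due to the moves inside $X$. The batch is \emph{admissible} if $H_B$ is satisfied.

\begin{lemma}[Repair]\label{lem:repair}
Let $H$ be satisfied and let $B$ be any batch. With two GH calls, we can find subpartitions $\cC_1,\cC_2$ such that
\begin{enumerate}
\item[(a)] $\sigma_H(C)<\ell_B(C)$ for every $C\in\cC_1\cup\cC_2$, and
\item[(b)] the moves of $B$ that lie inside no member of $\cC_1\cup\cC_2$ form an admissible batch.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{sweep} on $B$ computes a Gomory--Hu tree of $H_B$ and roots it at $s$. For each demand that is not met in $H_B$, it marks a lightest edge on the corresponding tree path; this takes $O(\log n)$ time with path-minimum queries. The vertex sets below marked edges are violated in $H_B$ and form a laminar family. The sweep returns the maximal ones and cancels all moves inside them. Let $\cC_1$ come from a sweep on $B$, and let $\cC_2$ come from a sweep on the remaining batch $B'$. Property (a) is immediate.

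Consider a demand $\{u,v\}$ that is not met in $H_B$. Let $C$ be the set below its marked edge, where $u\in C$ and $v\notin C$. We claim that for every $B^*\subseteq B'$,
\begin{equation}\label{eq:oneside}
\delta_{H_{B^*}}(Y)\ge r(u,v)\qquad\text{for all $Y\subseteq V$ with $u\in Y$ and $v\notin Y$.}
\end{equation}
Indeed, $C$ is a minimum $u$--$v$ cut in $H_B$, and $Y\cup C$ also separates $u$ from $v$. By submodularity, $\delta_{H_B}(Y)\ge\delta_{H_B}(Y\cap C)$. All moves inside $Y\cap C$ have been canceled, and they lie inside $Y$. Hence
\[
\delta_{H_{B^*}}(Y)\ge\delta_{H_B}(Y)+\ell_B(Y\cap C)\ge\delta_{H_B}(Y\cap C)+\ell_B(Y\cap C)=\delta_H(Y\cap C)\ge r(u,v).
\]

Canceling moves never lowers a cut, so a demand that is met stays met. Suppose that $\{u,v\}$ is still not met in $H_{B'}$. By \eqref{eq:oneside}, the set below its marked edge in the second sweep contains $v$ and not $u$. The same argument then gives \eqref{eq:oneside} with $u$ and $v$ exchanged. So after both sweeps, no set $Y\subseteq V$ violates this demand.
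\end{proof}

\subsection{Description of the Algorithm}

The algorithm has two phases. The first finds an optimal subpartition. The second calls the first repeatedly to find the cover.

\paragraph{Phase 1:} Let $n=|V|$ and $\Gamma:=11n^2$. Multiply all weights and demands by $\Gamma$, and then add $4n$ to the weight of $(s,v)$ for every $v\in V$. The resulting instance $\hat H$ has
\begin{equation}\label{eq:scale}
\sigma_{\hat H}(X)=\Gamma\sigma_H(X)+4n|X|.
\end{equation}
We maintain a cover $z$ of $\hat H$. Initially every coordinate equals $\Gamma r_{\max}$, where $r_{\max}\ge1$ bounds the demands of $H$. A \emph{pass} sets $A:=V$ and performs the following for $j=0,1,\dots,\lceil\log_2(\Gamma r_{\max})\rceil$:
\begin{enumerate}
\item Let $y_j(v):=\min\{2^j,z(v)\}$ for $v\in A$, and $y_j(v):=0$ for $v\notin A$.
\item Apply Lemma~\ref{lem:repair} to $\hat H+z$ and the batch with $y_j(v)$ deletions at each $v$.
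\item Remove from $A$ all vertices of the returned sets. Lower $z(v)$ by $y_j(v)$ for each $v$ that remains in $A$.
\end{enumerate}
By Lemma~\ref{lem:repair}(b), $z$ remains a cover. We stop after the first pass that lowers $z(V)$ by at most $n$. We take all sets returned during that pass, and merge intersecting sets until the family is a subpartition.

\begin{lemma}\label{lem:phase1}
The subpartition returned by Phase 1 is optimal for $H$.
\end{lemma}

\paragraph{Phase 2:} A subproblem consists of an instance $H$, an ordered set $U\subseteq V$ of \emph{free} vertices, and a cover $\beta$ supported on $U$. Its goal is the lexicographically smallest cover $z\le\beta$. Initially $U=V$. If $U$ is empty, there is nothing to do. If $U=\{u\}$, we set $z(u):=\nu(H)$, using Phase 1.

Otherwise, let $U_1$ and $U_2$ be the first and second halves of $U$. Put $H^+:=H+\beta|_{U_2}$, and use Phase 1 to find an optimal subpartition $\cX$ for $H^+$. We create the following subproblems, each with the restriction of $\beta$ to its free vertices.
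\begin{itemize}
\item For each $X\in\cX$ there is an \emph{inner} subproblem. It is obtained from $H^+$ by merging $V\setminus X$ into $s$. Its free vertices are $U_1\cap X$.
\item There is one \emph{outer} subproblem. It is obtained from $H$ by contracting each $X\in\cX$ into a vertex $x$ and adding $-\sigma_H(X)\ge0$ to the weight of $(s,x)$. Its free vertices are $U_2\setminus\bigcup\cX$.
\end{itemize}
We set $z:=0$ on $U_1\setminus\bigcup\cX$ and $z:=\beta$ on $U_2\cap\bigcup\cX$. The other coordinates in $U$ come from the recursive calls.

\begin{lemma}\label{lem:phase2}
Phase 2 returns the lexicographically smallest cover $z\le\beta$.
\end{lemma}

\subsection{Correctness of the Algorithm}

To prove Lemma~\ref{lem:phase1}, we show that a pass which makes little progress finds nearly tight sets.

\begin{lemma}\label{lem:pass}
Suppose a pass lowers $z(V)$ by $\Delta$, and let $\cC$ be the family of sets returned during the pass. At the end of the pass, $\cC$ covers the support of $z$, and
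\[
\sum_{C\in\cC}\sigma_{\hat H+z}(C)\le 2n+4\Delta.
\]
\end{lemma}
\begin{proof}
A vertex that never leaves $A$ has $z(v)=0$ after the last step. This proves the first claim. Let $\Delta_j$ be the decrease of $z(V)$ in step $j$. A vertex that is in $A$ at step $j+1$ lost $y_j(v)$ in step $j$, and has $y_{j+1}(v)\le2y_j(v)$. Hence $y_{j+1}(V)\le2\Delta_j$. Also $y_0(V)\le n$. By Lemma~\ref{lem:repair}(a), the two subpartitions of step $j$ have total slack at most $2y_j(V)$ at that time, and slacks only decrease afterwards. Summing over $j$ gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase1}]
After the last pass, the sets of $\cC$ have total slack at most $6n$ in $\hat H+z$, and all slacks are nonnegative. If two of them intersect, then \eqref{eq:posi} cannot hold, since its right side is at least $8n$. So \eqref{eq:sub} holds, and merging them does not raise the total slack. This argument applies to every merge. The resulting subpartition $\cX$ therefore has total slack at most $6n$ and covers the support of $z$. By \eqref{eq:scale},
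\[
\Gamma\cdot\dem_H(\cX)\ge z(V)-6n.
\]
For any subpartition $\cY$, the slacks in $\hat H+z$ are nonnegative, so \eqref{eq:scale} gives
\[
\Gamma\cdot\dem_H(\cY)\le z(V)+4n^2.
\]
Since $4n^2+6n<\Gamma$ and $\dem_H$ is integral, $\dem_H(\cX)\ge\dem_H(\cY)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase2}]
Let $z^*$ be the lexicographically smallest cover below $\beta$. It is a minimal cover, so Lemma~\ref{lem:minmax} settles the case $|U|=1$. We proceed by induction on $|U|$.

The vector $z^*|_{U_1}$ is a cover of $H^+$. It is minimal, since a smaller one together with $\beta|_{U_2}$ would be a cover of $H$ that precedes $z^*$. By Lemma~\ref{lem:minmax}, $z^*$ vanishes on $U_1\setminus\bigcup\cX$, and for each $X\in\cX$,
\[
z^*(U_1\cap X)=-\sigma_{H^+}(X)=-\sigma_H(X)-\beta(U_2\cap X).
\]
As $z^*(X)\ge-\sigma_H(X)$, it follows that $z^*=\beta$ on $U_2\cap X$ and that $X$ is tight in $H+z^*$. So $z^*$ agrees with the output $z$ on the coordinates that are fixed without recursion. Moreover, in each subproblem the restriction of $z^*$ to the free vertices is a cover. Hence so is the restriction of $\beta$, and the recursive calls are valid.

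Next we show that $z$ is a cover. In the inner subproblem of $X$, every cover has total at least $-\sigma_{H^+}(X)$, and $z^*$ attains this bound. The recursive call returns a minimal cover, which also attains it by Lemma~\ref{lem:minmax}. Thus $X$ is tight in $H+z$. A subset of $X$ has the same slack in $H+z$ as in the solved inner subproblem. A set that divides no member of $\cX$ has the same slack as in the solved outer subproblem. By Lemma~\ref{lem:contract}, $H+z$ is satisfied.

If $z\ne z^*$, the first coordinate where they differ is also the first such coordinate in its subproblem. By induction $z$ is smaller there, which contradicts the choice of $z^*$.
\end{proof}

\subsection{Running Time Analysis of the Algorithm}

The next two lemmas complete the proof of Theorem~\ref{thm:external}.

\begin{lemma}
Phase 1 makes $O(\log^2 n)$ GH calls.
\end{lemma}
\begin{proof}
A pass makes $O(\log n)$ calls. Let $g:=z(V)-\nu(\hat H)$ at the end of a pass, and let $z^*\le z$ be a minimal cover. For every set $C$ we have $(z-z^*)(C)\le\sigma_{\hat H+z}(C)$. Lemmas~\ref{lem:minmax} and~\ref{lem:pass} give $g=(z-z^*)(V)\le2n+4\Delta$. If the pass is not the last, then $\Delta>n$ and so $g\le6\Delta$. The gap before the pass was $g+\Delta$, so the pass reduced it by a factor of at least $7/6$. The initial gap is polynomially bounded, and hence there are $O(\log n)$ passes. The final merging is a connected components computation on sets of total size $O(n\log n)$.
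\end{proof}

\begin{lemma}
Phase 2 can be implemented with $O(\log^3 n)$ GH calls.
\end{lemma}
\begin{proof}
The number of free vertices halves at each level, so there are $O(\log n)$ levels. The free sets at one level are disjoint, so at most $n$ subproblems need to be solved there.

If a subproblem has $n'$ vertices other than $s$, then the values of $n'-1$ for its children add up to its own. So a level has at most $2n$ vertices other than copies of $s$. An edge or demand that avoids $s$ continues to do so in at most one child. There is at most one edge and one demand between $s$ and any other vertex. Thus a level has total size $O(m)$. Numbers stay polynomially bounded, because the total edge weight plus $\beta(U)$ does not grow from parent to child.

Finally, one run of Phase 1 serves a whole level. Identify the copies of $s$ in the instances for which optimal subpartitions are needed, and let $V_i$ be their remaining vertex sets. In the combined instance, $\delta(X)=\sum_i\delta(X\cap V_i)$ and $R(X)=\max_iR(X\cap V_i)$. Hence $\sigma(X)\ge\sum_i\sigma(X\cap V_i)$. If we intersect the members of an optimal subpartition with the sets $V_i$, it therefore stays optimal. Its part in each $V_i$ is then optimal for that instance, since otherwise we could improve it.
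\end{proof}

\section{Algorithm for Splitting Off}\label{sec:split}

In this section we prove Theorem~\ref{thm:split}, using $O(\log^4 n)$ GH calls. We rely on the existence theorem.

\begin{theorem}[Mader~\cite{Mader78}; see also \cite{Frank92b}]\label{thm:mader}
If a vertex $s$ of a multigraph has even degree and no incident bridge, then its edges can be paired so that splitting off all pairs preserves $\lambda(u,v)$ for all $u,v\ne s$.
\end{theorem}

Let $H$ be the input graph on $V\cup\{s\}$. Compute a Gomory--Hu tree of $H$, and contract a heaviest tree edge at $s$. This gives a tree on $V$ whose path minima are still the values $\lambda_H(u,v)$. We use its edges of positive weight as the demands. No demand involves $s$, and a batch of splits is admissible exactly when it preserves all connectivities within $V$.

From now on $H$ is the current graph, $b:=b_H$, and $M:=b(V)$ is the degree of $s$, which stays even. Initially $\lambda(s,v)\ge2$ for every neighbor $v$ of $s$, so:
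\begin{equation}\label{eq:two}
\text{any two neighbors of $s$ are $2$-edge-connected in every graph that meets the demands.}
\end{equation}
In particular, no bridge at $s$ ever appears: it would separate its other endpoint from another neighbor of $s$.

\subsection{Description of the Algorithm}

We use two ways of finding a large admissible batch. The first applies when the edges at $s$ are heavy, and needs no assumption on parity or bridges.

\begin{lemma}\label{lem:heavy}
There is an absolute constant $\kappa\ge1$ with the following property. Suppose that an instance is satisfied, no demand involves $s$, and $s$ has at most $k$ neighbors and degree $M\ge\kappa k>0$. Then two GH calls find an admissible batch of at least $M/600$ splits, of which $O(k)$ are distinct.
\end{lemma}

The second applies when many edges at $s$ are almost redundant.

\begin{lemma}\label{lem:light}
Suppose that $4\le M=O(n)$ in the current graph, and that we are given $y\le b$ with
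\begin{equation}\label{eq:y}
y(X)\le\sigma_H(X)+1\qquad\text{for all }X\subseteq V.
\end{equation}
Then $O(\log^3 n)$ GH calls find an admissible batch of at least $\frac16\lfloor y(V)/3\rfloor$ splits.
\end{lemma}

The algorithm works in rounds. If $M\ge\kappa n$, a round applies Lemma~\ref{lem:heavy} to $H$. If $M<3(\kappa+1)$, it tests each of the constantly many pairings of the edges at $s$ and stops; one of them is admissible by Theorem~\ref{thm:mader}.

In the remaining range, let $G$ be $H$ without the edges at $s$, and let $r^-$ be the demands lowered by one. By Theorem~\ref{thm:external}, compute a minimal cover $b'\le b$ for $(G,r^-)$ and an optimal subpartition $\cX$ for $(G,r^-)$ whose members are all violated. Put
\[
y:=b-b',\qquad H':=G+b'.
\]
(The notation $R$ and $\sigma$ continues to refer to the demands $r$.) Since $H'$ meets $r^-$, we have $\delta_{H'}(X)\ge R(X)-1$ for all $X$, which is \eqref{eq:y}. By Lemma~\ref{lem:minmax}, $b'$ vanishes outside $\bigcup\cX$, and each $X\in\cX$ is tight for $(H',r^-)$. Such an $X$ is violated in $(G,r^-)$, so $R(X)\ge2$, and therefore
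\begin{equation}\label{eq:member}
\delta_{H'}(X)=R(X)-1\qquad\text{for all }X\in\cX.
\end{equation}
As $H$ is satisfied, $y(X)\ge1$ for each member. Thus $|\cX|\le y(V)$. There are two cases.
\begin{enumerate}
\item If $b'(V)<\kappa\,y(V)$, apply Lemma~\ref{lem:light} to $H$ and $y$.
\item Otherwise, contract each member of $\cX$ in $(H',r^-)$. Now $s$ has at most $|\cX|$ neighbors and degree $b'(V)\ge\kappa|\cX|>0$. Apply Lemma~\ref{lem:heavy} to this instance. Each unit edge at $s$ corresponds to a unit edge of $H'$, so the result is also a batch $B$ for $H'$, and hence for $H$. Perform $B$ in $H$.
\end{enumerate}

In Case 2, the batch is computed for the lowered demands. The following lemma shows that this is enough. It is in the spirit of the successive augmentation results of Cheng and Jord\'an~\cite{CJ99}.

\begin{lemma}\label{lem:lift}
The batch $B$ of Case 2 is admissible for $H$ with the original demands.
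\end{lemma}

\subsection{Correctness of the Algorithm}

We prove the three lemmas in order. For the first, we need explicit expanders~\cite{GG81,HLW06}. There is a constant $d$ such that, for every square $N$, one can construct in $O(N)$ time a $d$-regular multigraph on $N$ vertices, possibly with loops, whose nontrivial eigenvalues have absolute value at most $d/12$. (Add loops to the Margulis--Gabber--Galil graph and take a fixed power.) By the expander mixing lemma, two disjoint sets $S_1,S_2$ of at least $N/6$ vertices each are joined by at least
\begin{equation}\label{eq:mixing}
\frac{d\,|S_1||S_2|}{N}-\frac{d}{12}\sqrt{|S_1||S_2|}\ \ge\ \frac{dN}{72}
\end{equation}
edges.

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
Let $N:=\lceil10\sqrt k\rceil^2$, so that $100k\le N\le121k$, and let $h:=\lfloor M/(N+k)\rfloor$. If $\kappa$ is large enough, then $h\ge4d$ and $Nh\ge0.98M$. Since $\sum_v\lfloor b(v)/h\rfloor\ge M/h-k\ge N$, we can form $N$ disjoint \emph{blocks}, each consisting of $h$ parallel unit edges at $s$. Identify the blocks with the vertices of the expander. For each expander edge other than a loop, put $q:=\lfloor h/(4d)\rfloor\ge h/(8d)$ splits between its two blocks into a batch $B$. This uses at most a quarter of each block, so $\ell_B(X)\le M/4$ for all $X$.

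Apply Lemma~\ref{lem:repair}, and let $C$ be a returned set. No demand involves $s$, so $R(C)=R(V\setminus C)$, and
\[
2b(C)-M=\sigma_H(C)-\sigma_H(V\setminus C)\le\sigma_H(C)<M/4.
\]
Thus $b(C)<5M/8$, and fewer than $2N/3$ blocks end in $C$.

For $i=1,2$, group the blocks by the member of $\cC_i$ in which they end, with all other blocks as singleton groups. Color the groups with two colors so that each color has at least $N/3$ blocks. To do so, take a group of size at least $N/3$ as the first color if there is one; otherwise add groups to the first color until its size reaches $N/3$.

The two colorings arrange the blocks in a $2\times2$ table, in which every row and column has at least $N/3$ blocks. On one of the diagonals, both cells have at least $N/6$ blocks. Indeed, a smaller cell on each diagonal would give a row or column with fewer than $N/3$. Call these two cells $S_1$ and $S_2$. A block in $S_1$ and a block in $S_2$ differ in both colorings, so a split between them lies inside no returned set. By \eqref{eq:mixing}, at least $qdN/72\ge Nh/576\ge M/600$ splits survive.
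\end{proof}

For Lemma~\ref{lem:light}, we \emph{mark} $y(v)$ of the unit edges $(s,v)$ for every $v$. We first show that admissible pairs of marked edges are plentiful. (See~\cite{LY13} for related structural results on non-admissible pairs.)

\begin{lemma}\label{lem:triple}
Suppose $M\ge4$ and \eqref{eq:y} holds. Among any three marked edges, there are two whose split is admissible.
\end{lemma}
\begin{proof}
Let $e_1,e_2,e_3$ be marked. Move their ends from $s$ to a new vertex $s'$, add a unit edge $(s,s')$, and call the result $\tilde H$. For $X\subseteq V$ we have $\delta_{\tilde H}(X)=\delta_H(X)$. If $j$ of the three edges end in $X$, then $\delta_H(X)\ge R(X)+j-1$ by \eqref{eq:y}, and so
\[
\delta_{\tilde H}(X\cup\{s'\})=\delta_H(X)-j+(3-j)+1\ge R(X)+3-j\ge R(X).
\]
Hence $\tilde H$ meets all demands.

The vertex $s'$ has degree $4$. If some $e_i$ were a bridge, it would separate its endpoint in $V$ from those of the other two edges. If $(s,s')$ were a bridge, it would separate the endpoint of $e_1$ from the endpoint of an edge that stayed at $s$. Both contradict \eqref{eq:two}. So Theorem~\ref{thm:mader} applies to $s'$. It pairs $(s,s')$ with one of the three edges, which restores that edge, and it pairs the other two with each other. The result is $H$ with these two edges split off.
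\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Form $t:=\lfloor y(V)/3\rfloor$ disjoint triples of marked edges. Form three batches of $t$ splits, each taking a different pair from every triple. Call a split \emph{good} if it is admissible by itself, and \emph{bad} otherwise. By Lemma~\ref{lem:triple}, one of the batches has at least $t/3$ good splits. We run the following procedure on all three and keep the largest result.

Given the batch $B$, let $a(v)$ be the number of unit edges $(s,v)$ that it uses. Since $\ell_B(X)\le a(X)$, the vector $a$ is a cover of $H_B$. Compute a minimal cover $z\le a$ of $H_B$ by Theorem~\ref{thm:external}. Select $z(v)$ of the used edges at each $v$, and cancel every split that contains a selected edge.

The remaining batch is admissible. If $X$ is violated in $H_B$, then
\[
\sigma_H(X)+1\le\ell_B(X)\le a(X)\le y(X)\le\sigma_H(X)+1,
\]
so equality holds throughout. Thus $X$ has slack exactly $-1$ in $H_B$, and every used edge that ends in $X$ belongs to a split inside $X$. Since $z(X)\ge1$, one of these splits is canceled, and this repairs $X$.

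We cancel at most $z(V)=\nu(H_B)$ splits. Violated sets have slack $-1$, so $\nu(H_B)$ is the size of a subpartition of violated sets. Each of these sets contains a bad split or at least two good splits, because one good split alone violates nothing. Hence $\nu(H_B)$ is at most the number of bad splits plus half the number of good splits. For the best batch, at least $t/6$ splits remain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
In the contracted instance, each contracted vertex is tight, so no split of the admissible batch lies inside it. Thus no split of $B$ lies inside a member of $\cX$. In $(H'_B,r^-)$, the members are therefore still tight, and their subsets have unchanged slack. A set that divides no member has the same slack as in the contracted instance after the splits. By Lemma~\ref{lem:contract}, $H'_B$ meets $r^-$.

Define $f(Y):=\delta_{H'_B}(Y)-R(Y)+1$ for $Y\subseteq V$. We have shown that $f\ge0$, and $f$ vanishes on $\cX$ by \eqref{eq:member}. Since $f$ is a slack function plus a constant, Lemma~\ref{lem:uncross} holds for it. Also,
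\[
\sigma_{H_B}(Y)=f(Y)+y(Y)-1.
\]
So $Y$ is violated in $H_B$ if and only if $f(Y)=y(Y)=0$.

Suppose there is such a set $Y$, and choose it inclusion-minimal. As $H$ is satisfied, some split of $B$ lies inside $Y$. Hence $Y$ meets some $X\in\cX$. Since $f(X)=f(Y)=0$, Lemma~\ref{lem:uncross} gives $f(Y\cap X)=0$ or $f(Y\setminus X)=0$. Both sets have $y$-value zero, so one of them is violated in $H_B$. It is not $Y\cap X$, which contains no split of $B$. It is not $Y\setminus X$, by minimality. This is a contradiction.
\end{proof}

\subsection{Running Time Analysis of the Algorithm}

Every round other than the last performs $\Omega(M)$ splits. For $M\ge\kappa n$, this is Lemma~\ref{lem:heavy}. In Case 1 we have $y(V)>M/(\kappa+1)\ge3$, so Lemma~\ref{lem:light} gives $\Omega(M)$ splits. In Case 2 we have $b'(V)\ge M/2$, so there are at least $M/1200$ splits.

The initial degree of $s$ is polynomially bounded, so there are $O(\log n)$ rounds. Each round makes $O(\log^3 n)$ GH calls. It adds $O(n)$ distinct edges, either by Lemma~\ref{lem:heavy} or because $M<\kappa n$. So all graphs have $m+O(n\log n)$ edges. Together with Theorem~\ref{thm:gh}, this proves Theorem~\ref{thm:split}.

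\section{Augmentation via Splitting Off}\label{sec:augment}

We now prove Theorems~\ref{thm:augment} and~\ref{thm:degree}. The reduction is Frank's~\cite{Frank92}. We give it in full, because components with little or no demand need care.

Call a component of $G$ \emph{marginal} if it contains no endpoint of a pair with $r(u,v)>\max\{1,\lambda_G(u,v)\}$. One GH call identifies these components. A marginal component is \emph{idle} if no demand joins it to another component; all its demands are then already met. Let $V'$ be the union of the non-marginal components, and let $G':=G[V']$, with the demands inside $V'$. We regard $G'$ as an instance in which $s$ is isolated.

\subsection{Augmentation with Degree Constraints}

If $G$ is connected, or if no demand equals $1$, then every marginal component is idle. So the next lemma gives the algorithm of Theorem~\ref{thm:degree}.

\begin{lemma}\label{lem:degree}
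If every marginal component is idle, the degree-constrained problem can be solved with $O(\log^4 n)$ GH calls.
\end{lemma}
\begin{proof}
For any solution $F$, the degrees $\deg_F$ on $V'$ form a cover of $G'$. So if $\beta|_{V'}$ is not a cover, there is no solution. Otherwise, compute a minimal cover $z\le\beta|_{V'}$, and put $\nu:=z(V')=\nu(G')$. By Lemma~\ref{lem:minmax}, every solution has $\deg_F(V')\ge\nu$, and hence weight at least $\lceil\nu/2\rceil$.

Every non-marginal component $K$ has $z(K)\ge2$. To see this, take $u\in K$ and $v$ with $r(u,v)>\max\{1,\lambda_G(u,v)\}$. If $v\notin K$, then $K$ has slack at most $-2$. If $v\in K$, then a minimum $u$--$v$ cut divides $K$ into two violated sets.

Suppose that $z'$ is a vector on $V$ with $z\le z'\le\beta$, that its total is even, and that $z'(K)\ne1$ for every component $K$. Then $G+z'$ is satisfied and has no bridge at $s$. Theorem~\ref{thm:split} turns it into a solution of weight at most $z'(V)/2$ that obeys the degree constraints. If $\nu$ is even, we take $z'=z$. If $\nu$ is odd and $\beta(V')>\nu$, we add one to a coordinate in $V'$ where $z<\beta$. In both cases the solution is optimal.

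It remains to treat the case where $\beta(V')=\nu$ is odd. We claim that every solution $F$ has $\deg_F(K)\ge3$ for some idle component $K$. If not, contract each idle component to a vertex, which has degree at most two. Remove these vertices one at a time, joining the two neighbors whenever there are two. This preserves the connectivities within $V'$ and raises no degree. We obtain a solution inside $V'$. Its degree sum is even, at least $\nu$, and at most $\beta(V')=\nu$, which is impossible.

So there is no solution unless some idle component $K$ has $\beta(K)\ge3$, and every solution has weight at least $(\nu+3)/2$. If there is such a $K$, we attain this bound by adding three units to $z$ within $K$.
\end{proof}

\begin{remark}
If there is no marginal component, the same algorithm also handles vertex costs, where a unit edge $(u,v)$ costs $c(u)+c(v)$ for some $c\ge0$. Order $V$ by decreasing cost. For each prefix $P$, the vector $z|_P$ is a minimal cover of $G+\beta|_{V\setminus P}$. Hence $x(P)\ge z(P)$ for every cover $x\le\beta$. If $\nu$ is odd, put the extra unit on the last vertex $v$ with $z(v)<\beta(v)$. A cover $x\le\beta$ of even total then has $x(P)\ge\nu+1-\beta(V\setminus P)=z'(P)$ for each prefix $P\ni v$. So $z'$ minimizes all prefix sums among such covers, and therefore minimizes the cost.
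\end{remark}

We now prove the hardness claim of Theorem~\ref{thm:degree}.

\begin{lemma}
It is NP-hard to decide whether the degree-constrained problem has a solution, even if $G$ has no edges and all listed demands equal $1$.
\end{lemma}
\begin{proof}
It is strongly NP-hard to decide whether positive integers $a_1,\dots,a_{3q}$ with sum $qL$ can be divided into $q$ classes of sum $L$ each (3-Partition~\cite{GJ79}). By scaling, assume $a_i\ge3$. For each $i$, create $a_i$ \emph{item} vertices with $\beta=1$, and link them by a path of unit demands. Add $q$ \emph{hub} vertices with $\beta=L$ and no demands.

In a solution, every item vertex has degree one. Two item vertices cannot be adjacent, since they would form a component of size $2<a_i$. So the item vertices use up the entire degree of the hubs. The solution thus consists of $q$ stars with $L$ leaves each, and the vertices of each item lie in one star. This gives the required classes. Conversely, such classes give such stars.
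\end{proof}

\subsection{Augmentation without Degree Constraints}

\begin{proof}[Proof of Theorem~\ref{thm:augment}]
Call two vertices \emph{related} if they are joined by a path of edges and demands. Each class of related vertices is a union of components of $G$, and is connected in $G+F$ for every solution $F$. Let $\mu$ be the number of marginal components, and let $g$ be the number of classes that avoid $V'$.

In each class, link the non-marginal components by a path of unit demands, and add these demands to $G'$. This instance has no marginal component. Solve it by Lemma~\ref{lem:degree}, with the degree bound $nr_{\max}$ at every vertex, which no optimal solution exceeds. Let $\mathrm{OPT}'$ be the weight of the result. Then add $\mu-g$ unit edges that attach the marginal components, so that every class becomes connected. This meets all unit demands. Every larger demand lies inside $V'$ or was already met. So we have a solution of weight $\mathrm{OPT}'+\mu-g$.

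Now let $F$ be any solution, and contract each marginal component to a vertex in $G+F$. At most $g$ components of the resulting graph avoid $V'$. Choose a root in each of them, and take all vertices of $V'$ as roots too. Grow a spanning forest from the roots, with one root in each tree. It consists of at least $\mu-g$ unit edges, all from $F$. Contract each tree into its root, and discard the roots outside $V'$. No two vertices of $V'$ are merged, and no connectivity within $V'$ decreases. We obtain a solution for $G'$, including the added unit demands, of weight at most $w(F)-(\mu-g)$. Hence $w(F)\ge\mathrm{OPT}'+\mu-g$.

The algorithm makes $O(\log^4 n)$ GH calls, and Theorem~\ref{thm:gh} gives the running time.
\end{proof}

\end{document}
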